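# The exact rate of decay of coefficients on homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a closed subgroup $H$ of a semisimple group $G$, Benoist and Liang proved that $\theta_{G/H}=\delta_{G/H}=1-1/p_{G/H}\ge\beta_{G/H}$. We identify the term missing from the last inequality and obtain an equality for every closed $H$ with $L^2(G/H)$ non-tempered. We show that the optimal bound for $K$-invariant coefficients is, at every point of $G$, exactly one positive spherical function. When $G$ is quasi-split and $H$ has finitely many components, we prove that this function is the one attached to an explicit flag variety $G/Q$.

## 1. Introduction

### 1.1 Notation

Let $G=KAN$ be the identity component of a noncompact real semisimple algebraic group. We write $\mathfrak a^+$ for the closed Weyl chamber, $\Pi$ for the simple roots, $W$ for the Weyl group, $\rho$ for the half sum of positive roots with multiplicities, and $\kappa:G\to\mathfrak a^+$ for the Cartan projection. The Killing form identifies $\mathfrak a$ with $\mathfrak a^*$. Inequalities between linear forms are meant on $\mathfrak a^+$.

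For $X\in\mathfrak a$, let $X^+$ be its dominant conjugate and put $\mathcal P_X=\operatorname{conv}(WX)$. Let $\iota$ be the opposition involution and $\mathfrak a^+_\iota$ its fixed cone in $\mathfrak a^+$. Let $(\omega_\alpha)$ be the basis dual to $\Pi$, and put
$$Y_\alpha=\omega_\alpha+\iota\omega_\alpha .$$
If $X$ acts on a real vector space $E$, then $\rho_E(X)$ is half the sum of the absolute values of the real parts of its eigenvalues. Thus $\rho_{\mathfrak g}(X)=2\rho(X^+)$ on $\mathfrak a$.

Let $H$ be a closed subgroup and $\pi$ the representation on $L^2(G/H)$. Put $d\nu_H=|\det\operatorname{Ad}_{\mathfrak h}h|^{1/2}dh$, where $dh$ is a left Haar measure. The exponents of [BL] are as follows.

- $\theta_{G/H}$ is the infimum of the $t\ge0$ such that the coefficients of functions in $C_c(G/H)$ are $O(e^{2(t-1)\rho\kappa(g)})$.
- $p_{G/H}$ is the infimum of the $p\ge1$ such that these coefficients lie in $L^p(G)$.
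- $\delta_{G/H}$ is the infimum of the $t\ge0$ with $\int_He^{-2t\rho\kappa}d\nu_H<\infty$ (see [BL, §4.4]).
- $\beta_{G/H}=\sup_{\mathfrak h}\rho_{\mathfrak h}/\rho_{\mathfrak g}$.

The representation $\pi$ is tempered if and only if $\theta_{G/H}\le1/2$.

Following Quint [Q], the *growth indicator* of a nonzero measure $\mu$ of at most exponential growth on a Euclidean space is
$$\psi_\mu(X)=\limsup_{R\to\infty,\ X'\to X}R^{-1}\log\mu\big(B(RX',1)\big).$$
We write $\psi_H$ for the growth indicator of $\mu_H=\kappa_*\nu_H$.

### 1.2 Previous results

For general closed $H$, the best result I know is the main theorem of Benoist–Liang [BL]:
$$\theta_{G/H}=\delta_{G/H}=1-1/p_{G/H}\ \ge\ \beta_{G/H}.\tag{1}$$
Building on Benoist–Kobayashi [BK1, BK2], they obtain equality when $H$ is reductive, and when $H$ has finitely many components and $\theta_{G/H}>1/2$.

For discrete $H$, Lutsko–Weich–Wolf [LWW] give sharp polyhedral bounds on the spherical spectrum in terms of $\psi_H$. Wolf [W] deduces temperedness when the limit cone avoids the cones spanned by $\omega_\alpha,\iota\omega_\alpha$. If $H$ is discrete and $\psi_H$ is concave, for instance if $H$ is Zariski dense, he also finds a real spectral parameter dominating the spectrum, and shows that it equals $\psi_H-\rho$ on a face of $\mathfrak a_\iota^+$.

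For complex $G$ and connected complex $H$, Benoist–Kobayashi [BK4] show that $\pi$ is tempered if and only if $\mathfrak n\cap\operatorname{Ad}(g)\mathfrak h=0$ for some $g$.

### 1.3 New results

Let $J$ be the Lie identity component of the real Zariski closure of $H$. Write $J=S\ltimes U$ with $S$ reductive and $U$ unipotent, and let $\operatorname{pr}:J\to S$ be the projection. By Borel–Tits, $J$ lies in a parabolic subgroup whose unipotent radical contains $U$. By Mostow, $S$ lies in a Levi factor and is stable under a Cartan involution of that factor. After conjugating $H$, we may therefore assume:

- $S$ is stable under the Cartan involution, $\mathfrak a_S=\mathfrak a\cap\mathfrak s$ is a Cartan subspace of $\mathfrak s$, and $U\subset N$;
- some $Z_0\in\mathfrak a$ centralizes $S$, and $e^{-tZ_0}ue^{tZ_0}\to1$ as $t\to+\infty$, locally uniformly in $u\in U$.

Let $\kappa_S:S\to\mathfrak a_S^+$ be a Cartan projection of $S$.

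A *hull* of $H$ is a closed group $\tilde H$ with $H\cap J\subset\tilde H\subset J$ such that:

- **(H1)** $\tilde H/(H\cap J)$ is compact, connected, and has an invariant probability measure;
- **(H2)** $V=\tilde H\cap U$ is connected;
- **(H3)** $\Lambda=\operatorname{pr}(\tilde H)$ is closed, and its Lie algebra is stable under the Cartan involution.

Hulls always exist (Lemma 5). Fix any one. By Zariski density, $\tilde H^0$ and $V$ are normal in $J$, and $\Lambda^0$ is normal in $S$. So $\Gamma=\Lambda/\Lambda^0$ is a discrete subgroup of the reductive group $S/\Lambda^0$.

Decompose $\mathfrak a_S=\mathfrak a_1\oplus\mathfrak a_2$ orthogonally, with $\mathfrak a_1=\mathfrak a\cap\operatorname{Lie}\Lambda$. Then $\mathfrak a_2$ is a Cartan subspace of $S/\Lambda^0$, and $\Gamma$ has a growth indicator $\psi_\Gamma$ on it. For $X=X_1+X_2\in\mathfrak a_S^+$ put
$$\Psi_H(X)=\rho_{\tilde{\mathfrak h}}(X)+\psi_\Gamma(X_2),\qquad
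\tilde\beta_{G/H}=\max\Big(0,\ \sup_{X\in\mathfrak a_S^+\setminus0}\frac{\Psi_H(X)}{\rho_{\mathfrak g}(X)}\Big).$$

**Theorem A.** *For every closed subgroup $H$,*
$$\theta_{G/H}=\delta_{G/H}=1-1/p_{G/H}\ \ge\ \tilde\beta_{G/H}\ \ge\ \beta_{G/H}.$$
*If $\theta_{G/H}>1/2$, then*
$$\theta_{G/H}=\tilde\beta_{G/H}=\max_{\alpha\in\Pi}\frac{\psi_H(Y_\alpha)}{2\rho(Y_\alpha)},$$
*and the supremum defining $\tilde\beta_{G/H}$ is attained at a conjugate of some $Y_\alpha$. If $V=\{1\}$, then $\theta_{G/H}=\tilde\beta_{G/H}$ with no condition on $\theta_{G/H}$.*

The threshold is optimal: for $N\subset SL_2(\mathbb R)$ one has $\theta=1/2$ and $\tilde\beta=0$.

For a mixed example, take $H=\Gamma\ltimes\mathbb R^2\subset SL_3(\mathbb R)$, where $\Gamma\subset SL_2(\mathbb R)$ is discrete with critical exponent $d>1/2$. Then $\beta=0$, while Theorem A gives $\theta=\tilde\beta=(1+2d)/4$.

Theorem A comes from an exact, vector-valued statement. Let $\varphi_\lambda$ be the spherical function with parameter $\lambda\in\mathfrak a^*$, normalized so that $\varphi_\rho=1$.

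**Theorem B.** *For every closed subgroup $H$ there is a unique $\lambda_H\in\mathfrak a^+_\iota$ with the following properties.*

*(a) For every $g\in G$,*
$$\sup\big\{|\langle\pi(g)v,w\rangle|:\ v,w\ K\text{-invariant unit vectors}\big\}=\varphi_{\lambda_H}(g).$$

*(b) One has $\psi_H\le\rho+\lambda_H$, and for every $Y\in\mathfrak a^+_\iota$,*
$$\lambda_H(Y)=\max_{Z\in\mathfrak a^+\cap\mathcal P_Y}\big(\psi_H(Z)-\rho(Z)\big)=\max_{X\in\mathfrak a_S^+\cap\mathcal P_Y}\big(\Psi_H(X)-\rho(X^+)\big).$$

*(c) $\max(\theta_{G/H},\frac12)=\frac12\big(1+\max_{\mathfrak a^+\setminus0}\lambda_H/\rho\big)$.*

For a standard parabolic subgroup $Q=LN_Q$, let $\rho_L$ be the half sum of the positive roots of $L$, with multiplicities.

**Theorem C.** *Let $G$ be quasi-split, for example split or complex. Let $H$ be closed with finitely many components. There is a unique standard parabolic subgroup $Q=LN_Q$ such that $\mathfrak n\cap\operatorname{Ad}(g)\mathfrak h$ is $N$-conjugate to $\mathfrak n\cap\mathfrak l$ for Zariski-generic $g\in G$. It satisfies*
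$$\lambda_H=\lambda_Q=\rho_L^+,\qquad \max(p_{G/H},2)=p_{G/Q}.$$
*In particular, $L^2(G/H)$ is tempered if and only if $\mathfrak n\cap\operatorname{Ad}(g)\mathfrak h=0$ for some $g\in G$.*

For example, in $SL_4(\mathbb R)$ the values $p_{G/H}>2$ taken by such subgroups are exactly $3,4,6,\infty$.

The quasi-split hypothesis cannot be dropped. For $n\ge4$, the pair $SO_0(n-1,1)\subset SO_0(n,1)$ has $\theta=(n-2)/(n-1)$, whereas flag varieties give only $1/2$ and $1$.

**Relation to earlier work.** We use the equalities in (1) and do not reprove them. The formula $\theta=\tilde\beta$ reduces to results of [BL] when $H$ has finitely many components, or is discrete and Zariski dense. For discrete groups with concave $\psi_H$, Theorem B(a) and our assertions about $\psi_H$ essentially follow from [LWW, W]. What is new in Theorems A and B is their validity for all closed subgroups, with no concavity assumption, and the formulas involving $\Psi_H$. Theorem C replaces the temperedness criterion of [BK4] by the exact decay, and extends it to real subgroups of quasi-split groups. Its proof uses no classification.

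## 2. Preliminaries

We use the following standard facts. For (F1) and (F2), see [He, Ch. IV], [BQ] and [BL, §2].

**(F1)** One has $|\kappa(xgy)-\kappa(g)|\le|\kappa(x)|+|\kappa(y)|$, and $\phi\circ\kappa$ is subadditive for dominant $\phi$. For $Z\in\mathfrak a^+$, the set $\{|\kappa-Z|\le1\}$ has Haar measure $\asymp e^{2\rho(Z)}$. Kostant's theorem gives $X\in\mathcal P_{\kappa(e^Xn)}$ for $X\in\mathfrak a$ and $n\in N$.

**(F2)** The convolution algebra $\mathcal M$ of compactly supported bi-$K$-invariant measures is commutative, and $\sigma\mapsto\int\varphi_\lambda\,d\sigma$ is a character of it. One has $\varphi_\lambda(g^{-1})=\varphi_{-\lambda}(g)$, and $\varphi_\lambda=\varphi_\mu$ exactly when $\mu\in W\lambda$. For dominant $\lambda$ and some $d$,
$$e^{(\lambda-\rho)(Z)}\le\varphi_\lambda(e^Z)\ll(1+|Z|)^de^{(\lambda-\rho)(Z)}\qquad(Z\in\mathfrak a^+).$$
For bi-$K$-invariant $f\ge0$,
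$$\int_Gf\varphi_0=\int_{\mathfrak a}e^{\rho(X)}\int_Nf(e^Xn)\,dn\,dX.$$

**(F3)** (Furstenberg, Karpelevich; see [F], [GJT, Ch. XIII].) Every positive spherical function is $\varphi_\lambda$ for some real $\lambda$.

Growth indicators are homogeneous, upper semicontinuous, and vanish at $0$. They do not change if unit balls are replaced by balls of another fixed radius. Let $\phi$ be continuous and positively homogeneous of degree one. If $\Omega$ is compact and $\Omega_R$ lies within distance $o(R)$ of $R\Omega$, then
$$\limsup_{R\to\infty}R^{-1}\log\int_{\Omega_R}e^{-\phi}d\mu\le\max_\Omega(\psi_\mu-\phi).\tag{2}$$
To see this, cover $\Omega_R$ by polynomially many unit balls, choose the ball contributing most, and extract a limit of the rescaled centres.

Taking for $\Omega$ the unit sphere, we see that $\psi_\mu\le\phi$ if and only if $\int e^{-\phi-\varepsilon|\cdot|}d\mu<\infty$ for all $\varepsilon>0$. Hence (1) gives
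$$\theta_{G/H}=\min\{t\ge0:\psi_H\le2t\rho\}.\tag{3}$$

**Lemma 1.** *Let $\lambda,\mu,Y$ be dominant.*

*(i) Suppose $Y$ is orthogonal to every simple root orthogonal to $\lambda$. Then $Y$ is the only maximum point of $\lambda$ on $\mathfrak a^+\cap\mathcal P_Y$.*

*(ii) If $\lambda(\omega_\alpha)\le\mu(\omega_\alpha)$ for all $\alpha\in\Pi$ with $\langle\lambda,\alpha\rangle>0$, then $\lambda\le\mu$.*

*Proof.* (i) For $Z\in\mathfrak a^+\cap\mathcal P_Y$, the vector $\xi=Y-Z$ is a nonnegative combination of simple roots, so $\lambda(\xi)\ge0$. If $\lambda(\xi)=0$, then $\xi\perp Y$, and $|\xi|^2=-\langle\xi,Z\rangle\le0$.

(ii) Write $\mu-\lambda=\xi_+-\xi_-$, where $\xi_\pm$ are nonnegative combinations of disjoint sets of simple roots. By hypothesis $\xi_-\perp\lambda$. So $0\le\langle\mu-\lambda,\xi_-\rangle\le-|\xi_-|^2$. ∎

## 3. The spherical parameter

Realize $L^2(G/H)$ as a space of functions on $G$ satisfying $F(xh)=|\det\operatorname{Ad}_{\mathfrak h}h|^{-1/2}F(x)$, with $G$ acting by left translation. For $0\le u\in C_c(G)$ put $u^\flat(x)=\int_Hu(xh)\,d\nu_H(h)$. These vectors span a dense subspace, and the quotient integration formula gives
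$$\langle F,u^\flat\rangle=\int_GFu .$$

Fix a nonzero bi-$K$-invariant $u\ge0$ in $C_c(G)$. Put $v=u^\flat$ and $c_u(g)=\langle\pi(g)v,v\rangle$. As in [BL, §5], there is $r>0$ such that
$$\mu_H(B(Z,1))\ll\int_{|\kappa(g)-Z|\le r}c_u(g)\,dg,\qquad c_u(g)\ll e^{-2\rho\kappa(g)}\mu_H\big(B(\kappa(g),r)\big).\tag{4}$$

Indeed, $c_u\,dg=u*\nu_H*\check u$, where $\check u(g)=u(g^{-1})$. With (F1), this gives the first bound. For the second, choose a bi-$K$-invariant $u'\in C_c(G)$ with $u'(bx)\ge u(x)$ whenever $|\kappa(b)|\le1$. Then $c_u(g)\le c_{u'}(g')$ whenever $|\kappa(g')-\kappa(g)|\le1$. Average over these $g'$ and use the convolution identity for $u'$.

**Proposition 2.** *There is $\lambda_H\in\mathfrak a_\iota^+$ such that $\|\pi(\sigma)\|=\int\varphi_{\lambda_H}d\sigma$ for every positive $\sigma\in\mathcal M$.*

*Proof.* Let $\mathcal S$ be the set of nonzero positive $\sigma\in\mathcal M$ that are invariant under inversion. It is convex, and it is closed under convolution because $\mathcal M$ is commutative.

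*Step 1: a rank-one minorant.* Given $0\le u'\in C_c(G)$, choose a positive $\tau\in\mathcal M$ with continuous density $k$ such that $k(xy^{-1})\ge u'^\flat(x)u(y)$ for $x\in\operatorname{supp}u'$ and $y\in\operatorname{supp}u$. Then
$$\pi(\tau)F\ge\langle F,v\rangle\,u'^\flat\qquad\text{for all }F\ge0.\tag{5}$$
This holds on $\operatorname{supp}u'$ by construction, hence on $(\operatorname{supp}u')H$ by equivariance. Elsewhere the right side vanishes.

Let $T=\pi(\sigma)$ with $\sigma\in\mathcal S$. It is self-adjoint, preserves positivity, and commutes with $\pi(\tau)$. Taking $F=v$ in (5) gives $\|T^nu'^\flat\|\ll\|T^nv\|$, uniformly in $n$. By density and the spectral theorem,
$$\|T\|=\lim_{n\to\infty}\langle T^{2n}v,v\rangle^{1/2n}.\tag{6}$$
Also $T\ne0$, since $Tv\ne0$.

*Step 2: the norm is multiplicative.* Let $T_1,T_2\in\pi(\mathcal S)$. Applying (5) with $u'=u$ gives
$$\langle T_1^{2n}v,v\rangle\langle T_2^{2n}v,v\rangle\le\langle T_1^{2n}\pi(\tau)T_2^{2n}v,v\rangle\ll\|T_1T_2\|^{2n}.$$
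By (6), $\|T_1T_2\|=\|T_1\|\|T_2\|$.

*Step 3: a character attaining all norms.* Consider the unital commutative $C^*$-algebra generated by $\pi(\mathcal M)$ on the $K$-invariant vectors. For $\sigma\in\mathcal S$, let $E_\sigma$ be the nonempty compact set of its characters $\chi$ with $|\chi(\sigma)|=\|\pi(\sigma)\|$. Step 2 gives $E_{\sigma*\sigma'}\subset E_\sigma\cap E_{\sigma'}$. So some $\chi$ belongs to every $E_\sigma$.

On the convex set $\mathcal S$, this character is real, never vanishes, and equals $1$ at the unit. Hence $\chi(\sigma)=\|\pi(\sigma)\|$ on $\mathcal S$.

Now let $\sigma\in\mathcal M$ be any positive measure and put $z=\chi(\sigma)$. Then $2\operatorname{Re}z^n=\chi(\sigma^{*n}+\check\sigma^{*n})\ge0$ for all $n\geq1$, which forces $z\ge0$. Moreover $z^2=\chi(\check\sigma*\sigma)=\|\pi(\sigma)\|^2$.

On $C_c(K\backslash G/K)$, the character $\chi$ is nonzero and $L^1$-bounded. It is therefore integration against a spherical function $\varphi$. The same holds on $\mathcal M$, because $C_c(K\backslash G/K)$ is an ideal. The function $\varphi$ is positive and invariant under inversion. By (F3) and (F2), $\varphi=\varphi_{\lambda_H}$ with $\lambda_H\in\mathfrak a_\iota^+$. ∎

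Taking for $\sigma$ the invariant probability measure on $KgK$ proves Theorem B(a), and hence the uniqueness of $\lambda_H$.

**Proposition 3.** *One has $\psi_H\le\rho+\lambda_H$, and $\lambda_H(Y)=\max_{\mathfrak a^+\cap\mathcal P_Y}(\psi_H-\rho)$ for $Y\in\mathfrak a_\iota^+$.*

*Proof.* Since $c_u\le\|v\|^2\varphi_{\lambda_H}$, the first bound in (4) and (F2) give $\psi_H\le\rho+\lambda_H$. So the maximum $m$ in the statement is at most $\lambda_H(Y)$.

Fix $t>0$ and let $\sigma$ be the invariant probability measure on $Ke^{tY}K$. It lies in $\mathcal S$ because $\iota Y=Y$. By subadditivity, $\kappa(g)\in nt\mathcal P_Y$ on the support of $\sigma^{*n}$. On that support, (4) and (2) give
$$c_u(g)\le e^{ntm+o(n)}e^{-\rho\kappa(g)}\le e^{ntm+o(n)}\varphi_0(g).$$
Integrate against $\sigma^{*n}$ and use (F2), (6) and Proposition 2. This yields
$$\varphi_{\lambda_H}(e^{tY})=\|\pi(\sigma)\|\le e^{tm}\varphi_0(e^{tY}).$$
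By (F2), $e^{t\lambda_H(Y)}\ll(1+t)^de^{tm}$. Let $t\to\infty$. ∎

**Corollary 4.** *Theorem B(c) holds. If $\theta_{G/H}>1/2$, there is $\alpha\in\Pi$ with $\langle\lambda_H,\alpha\rangle>0$ and*
$$\psi_H(Y_\alpha)=(\rho+\lambda_H)(Y_\alpha)=2\theta_{G/H}\,\rho(Y_\alpha).$$

*Proof.* If $\lambda_H=0$, then $\theta_{G/H}\le1/2$ by (3).

Otherwise, choose $\alpha$ maximizing $t=\lambda_H(\omega_\alpha)/\rho(\omega_\alpha)$ among the simple roots with $\langle\lambda_H,\alpha\rangle>0$. Lemma 1(ii) gives $\lambda_H\le t\rho$. By $\iota$-invariance, equality holds at $Y_\alpha$.

Lemma 1(i) applies to $\lambda_H$ and $Y_\alpha$. Since $\psi_H-\rho\le\lambda_H$, the maximum in Proposition 3 can only be attained at $Y_\alpha$. Thus $\psi_H\le(1+t)\rho$, with equality at $Y_\alpha$. By (3), $2\theta_{G/H}=1+t$. ∎

## 4. Hulls

**Lemma 5.** *Every closed subgroup has a hull, and any hull satisfies $\psi_{\tilde H}=\psi_H$.*

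*Proof.* The group $H_1=H\cap J$ has finite index in $H$ and is Zariski dense in $J$.

Under (H1), the modular function of $\tilde H$ restricts to that of $H_1$. Haar measure on $\tilde H$ is an average of left translates of Haar measure on $H_1$ by elements of a compact set. So (F1) gives $\psi_{\tilde H}=\psi_{H_1}$. In the same way $\psi_H=\psi_{H_1}$.

For existence, choose $\tilde H$ of maximal dimension subject to (H1). It has the following property.

> (†) If $F$ is a closed connected normal subgroup of $J$, and $F/(F\cap\tilde H)$ is compact with an invariant probability measure, then $F\subset\tilde H$.

Indeed, $F\tilde H$ is closed. The $F$-invariant probability measure on $F\tilde H/\tilde H$ is unique, hence $F\tilde H$-invariant. So $F\tilde H$ satisfies (H1), and maximality applies.

*Proof of (H2).* The Zariski closure $F$ of $\tilde H\cap U$ is connected and normal in $J$. The quotient $F/(\tilde H\cap U)$ is compact with an invariant measure [R, Thm 2.1]. By (†), $F=\tilde H\cap U$.

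*The radical.* Let $R=Z(S)^0U$ be the radical of $J$, and put $\Delta=(\tilde H\cap R)/V$. Since $[J,R]\subset U$, the group $\Delta$ commutes with $\tilde H/V$. By Zariski density it is central in $J/V$.

The centre of $J/V$ has finitely many components. Its identity component is $T\times E$, where $T$ is a compact torus and the vector group $E$ is the product of a connected split torus and a unipotent group. Let $E'$ be the span of the projection of $\Delta\cap(T\times E)$ to $E$. Applying (†) to the preimage of $T\times E'$ shows that $T\times E'\subset\Delta$, with finite index.

Hence $\Lambda\cap Z(S)^0=\operatorname{pr}(\tilde H\cap R)$ is a finite extension of the product of a compact torus and a vector subgroup of the split part of $Z(S)^0$. It is closed, and its Lie algebra is stable under the Cartan involution.

*Proof of (H3).* The group $\tilde H^0R$ is closed, because connected normal Lie subgroups of the semisimple group $J/R$ are closed. We use Auslander's theorem [R, Thm 8.24]: modulo a closed connected solvable normal subgroup, the closure of the image of a discrete subgroup has solvable identity component.

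Apply this to $\tilde H/\tilde H^0\subset J/\tilde H^0$. The closure of the image of $\tilde H$ in the semisimple group $J/\tilde H^0R$ has a solvable Lie algebra. This algebra is an ideal by Zariski density, so it is zero. Thus $\tilde HR$ is closed.

Suppose $\operatorname{pr}(h_n)$ converges, with $h_n\in\tilde H$. The map $\tilde H\to\tilde HR/R$ is open. So after extraction $h_n=h'_nr_n$, with $h_n'$ convergent in $\tilde H$ and $r_n\in\tilde H\cap R$. Since $\operatorname{pr}(\tilde H\cap R)$ is closed, the limit of $\operatorname{pr}(h_n)$ lies in $\Lambda$. So $\Lambda$ is closed.

Finally, $\operatorname{Lie}\Lambda$ is an ideal of $\mathfrak s$. It is the sum of its central part and of simple ideals, all stable under the Cartan involution. ∎

Let $\mu_\Lambda$ be the image of Haar measure on $\Lambda$ under $\kappa_S$, with growth indicator $\psi^S_\Lambda$. The group $S$ is the almost direct product of $\Lambda^0$ and a commuting subgroup with Cartan subspace $\mathfrak a_2$. So $\mu_\Lambda$ is the product of the Cartan images of Haar measure on $\Lambda^0$ and of counting measure on $\Gamma$. The first factor gives mass $\asymp e^{\rho_{\operatorname{Lie}\Lambda}(X_1)}$ to the unit ball around a point $X_1$ of its chamber. As an $S$-module, $\tilde{\mathfrak h}\simeq\mathfrak v\oplus\operatorname{Lie}\Lambda$. Therefore
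$$\Psi_H=\psi^S_\Lambda+\rho_{\mathfrak v}.\tag{7}$$

## 5. Proofs of Theorems A and B

Until the final paragraphs of this section, we write $H$ for the hull. By Lemma 5 this does not change $\psi_H$.

For $f\ge0$ on $G$ and $h\in J$, put
$$f_V(h)=(\det\operatorname{Ad}_{\mathfrak v}h)^{1/2}\int_Vf(hx)\,dx=(\det\operatorname{Ad}_{\mathfrak v}h)^{-1/2}\int_Vf(xh)\,dx.\tag{8}$$
The group $S$ acts on its ideals with determinant one. Identifying $H/V$ with $\Lambda$, we get
$$\int_Hf\,d\nu_H=\int_\Lambda f_V.\tag{9}$$

The next lemma plays the role of the domination argument of [BK2]. It is uniform in the unipotent part of $h$.

**Lemma 6.** *Let $f=e^{-\ell\circ\kappa}$, where $\ell$ is $M$-Lipschitz. Let $h\in J$ and $X=\kappa_S(\operatorname{pr}h)$. Then $X\in\mathcal P_{\kappa(h)}$, and*
$$f(h)\ \ll\ e^{-\rho_{\mathfrak v}(X)}f_V(h)\ \ll\ e^{-\rho(X^+)}\int_Gf\varphi_0 .$$
*The constants depend only on $M$ and the groups.*

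*Proof.* Write $h=k_1e^Xuk_2$ with $k_i\in K\cap S$ and $u\in U$. All terms are bi-invariant under $K\cap S$, so we may assume $h=e^Xu$. Kostant's theorem gives the first claim.

Choose connected subgroups $\{1\}=V_0\subset\dots\subset V_m=N$, passing through $V$ and $U$, each normal of codimension one in the next, and all normalized by $\exp(\mathfrak a_S)U$. Below $U$, take a flag through $\mathfrak v$ invariant under this split solvable group. Above $U$, add at each step an $\mathfrak a_S$-eigenvector from the normalizer of $\mathfrak v_i$ in $\mathfrak n$, which is strictly larger than $\mathfrak v_i$.

Define $f_i$ by (8) with $V_i$ in place of $V$. Let $\chi_i$ be the weight of $\mathfrak a_S$ on $\mathfrak v_i/\mathfrak v_{i-1}$, and fix $e_i\in\mathfrak v_i\setminus\mathfrak v_{i-1}$. By (F1), multiplication on either side by $\exp(te_i)$, $0\le t\le1$, changes $f$ by a bounded factor.

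Restrict the first integral in (8) to $V_{i-1}\exp([0,1]e_i)$, and the second to $\exp([0,1]e_i)V_{i-1}$. This gives $f_i(h)\gg e^{\pm\chi_i(X)/2}f_{i-1}(h)$ for both signs, that is,
$$f_i(h)\gg e^{|\chi_i(X)|/2}f_{i-1}(h).$$
The exponents add up to $\rho_{\mathfrak v}(X)$ for $i\le\dim V$, and to $\rho_{\mathfrak n}(X)=\rho(X^+)$ in total.

Finally, $f_0=f$ and $f_m(h)=e^{\rho(X)}\int_Nf(e^Xn)\,dn$. The latter varies by a bounded factor as $X$ ranges over a unit ball of $\mathfrak a$. By (F2) it is $\ll\int_Gf\varphi_0$. ∎

**Proposition 7.** *For $Z\in\mathfrak a^+$,*
$$\psi_H(Z)-\rho(Z)\le\max_{X\in\mathfrak a_S^+\cap\mathcal P_Z}\big(\Psi_H(X)-\rho(X^+)\big).$$

*Proof.* Take $\ell=(|\rho|+1)\,|\cdot-Z|$. Then $f\gg1$ on $\{|\kappa-Z|\le1\}$, and $\int_Gf\varphi_0\ll(1+|Z|)^de^{\rho(Z)}$.

If a coset $hV$ meets $\{|\kappa-Z|\le1\}$, then $\kappa_S(\operatorname{pr}h)\in\mathcal P_Z+B(0,1)$. So (9) and Lemma 6 give, uniformly in $Z$,
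$$\mu_H(B(Z,1))\ll(1+|Z|)^de^{\rho(Z)}\int_{\mathcal P_Z+B(0,1)}e^{\rho_{\mathfrak v}(X)-\rho(X^+)}\,d\mu_\Lambda(X).$$
Now apply (2) and (7). ∎

For the reverse inequality, the difficulty is that lifts to $H$ of elements of $\Lambda$ may have very large unipotent parts. We make these negligible by taking long products. The tool is a measure version of Quint's generic product [Q], which builds on [AMS]. Write $|E|$ for Haar measure on $\Lambda$.

**Lemma 8.** *There are a finite set $F\subset\Lambda$ and constants $c,C>0$ with the following property. Let $E,E'\subset\Lambda$ be compact, with $\kappa_S(E)\subset B(X,1)$ and $\kappa_S(E')\subset B(X',1)$. Then there are a compact set $E''\subset EFE'$ and a point $X''$ with*
$$\kappa_S(E'')\subset B(X'',1),\qquad|X''-X-X'|\le C,\qquad|E''|\ge c|E||E'|.$$

*Proof.* Choose finitely many irreducible real algebraic representations $\tau_j$ of $S$, with norms satisfying $\log\|\tau_j(s)\|=\chi_j(\kappa_S(s))$, whose highest weights $\chi_j$ span $\mathfrak a_S^*$ [BQ, Ch. 8].

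Given endomorphisms $a_j,b_j$ of norm one, the conditions $a_j\tau_j(s)b_j\ne0$ for all $j$ define a nonempty Zariski-open subset of $S$. This subset meets $\Lambda$. By compactness of the unit spheres, there is a finite $F\subset\Lambda$ such that, for all $g,g'\in S$, some $s\in F$ satisfies
$$|\kappa_S(gsg')-\kappa_S(g)-\kappa_S(g')|\le C_0.\tag{10}$$

*Claim.* Suppose $gg'=ke^Zk'$ is a Cartan decomposition in $S$, with $Z=\kappa_S(g)+\kappa_S(g')+O(1)$. Then $g\in ke^{\kappa_S(g)}\Omega$ for a fixed compact set $\Omega$.

To prove this, assume $k=k'=1$. Let $N_S$ and $\bar N_S$ be the opposite Iwasawa unipotent subgroups of $S$. Write $g=ne^Yk_1$ with $n\in N_S$. Then $g'\in k_1^{-1}e^{Z-Y}N_S$. Kostant's theorem gives
$$\chi_j(Y)\le\chi_j(\kappa_S(g)),\qquad\chi_j(Z-Y)\le\chi_j(\kappa_S(g')).$$
So $Y=\kappa_S(g)+O(1)$, and $e^{-\kappa_S(g)}g\in N_S\Omega_1$ for a fixed compact set $\Omega_1$. The same argument applies to $\bar N_S$. The set $N_S\Omega_1\cap\bar N_S\Omega_1$ is compact, because multiplication $\bar N_S\times N_S\to S$ is a closed embedding. This proves the claim.

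Choose $s\in F$ such that (10) holds on a compact subset of $E\times E'$ of measure at least $|E||E'|/\#F$. Push the measure on this subset forward by $(g,g')\mapsto gsg'$.

By the claim, applied to $g$ and $sg'$, the possible first factors of a given product lie in a left translate of a fixed compact set $\Omega'$. Their measure is at most $|\Lambda\cap\Omega'^{-1}\Omega'|$. So the pushed-forward measure has bounded density, and the image has measure $\gg|E||E'|$.

The Cartan projection of the image is covered by boundedly many unit balls at bounded distance from $X+X'$. Keep the ball carrying the most mass. ∎

**Proposition 9.** *If $\phi$ is dominant and $\psi_H\le\phi$, then $\Psi_H(X)\le\phi(X^+)$ for all $X\in\mathfrak a_S^+$.*

*Proof.* Replacing $\phi$ by $\phi+\varepsilon\rho$, we may assume that $f=e^{-\phi\circ\kappa}$ is $\nu_H$-integrable. Fix $X$, and put $E=\{s\in\Lambda:|\kappa_S(s)-X|\le1\}$. Below, $c$ and $C$ are independent of $X$ and $k$.

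Iterating Lemma 8 gives compact sets $E_k\subset E(FE)^{k-1}$ with
$$|E_k|\ge c^k|E|^k,\qquad|\kappa_S(s)-kX|\le Ck\quad(s\in E_k).$$

Choose a compact subset of $H$ projecting onto $E\cup F$. Conjugation by $z=e^{-tZ_0}$, for $t$ large depending on $X$, sends each element $h$ of this subset to $\operatorname{pr}(h)b$ with $|\kappa(b)|\le1$. By subadditivity of $\phi\circ\kappa$, every element of $E_k$ therefore has a lift $h\in H$ with
$$\phi\kappa(h)\le k\phi(X^+)+Ck+\phi\kappa(z)+\phi\kappa(z^{-1}).$$

By (9) and the lower bound in Lemma 6, there is $c_X>0$ such that, for all $k$,
$$\infty>\int_Hf\,d\nu_H\ge\int_{E_k}f_V\ge c_X\Big(c\,|E|\,e^{\rho_{\mathfrak v}(X)-\phi(X^+)}\Big)^k.$$
Hence $|E|\le c^{-1}e^{\phi(X^+)-\rho_{\mathfrak v}(X)}$ for every $X$. Conclude by (7). ∎

**Proof of Theorem B.** Only the second equality in (b) remains. Proposition 9 with $\phi=\rho+\lambda_H$ gives
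$$\Psi_H(X)-\rho(X^+)\le\lambda_H(X^+).\tag{11}$$
So the last maximum in (b) is at most $\lambda_H(Y)$. The reverse inequality follows from Propositions 3 and 7, since $\mathcal P_Z\subset\mathcal P_Y$ for $Z\in\mathcal P_Y$. ∎

**Proof of Theorem A.** By (3), Proposition 9 applies with $\phi=2\theta_{G/H}\rho$. This gives $\tilde\beta\le\theta$.

Let $X\in\mathfrak h\subset\tilde{\mathfrak h}$. In every algebraic representation of $J$, the real parts of the eigenvalues of $X$ are the eigenvalues of the hyperbolic part of $\operatorname{pr}(X)$. By (H3), that part is $S$-conjugate to some $X'\in\mathfrak a_1\cap\mathfrak a_S^+$. Thus $\rho_{\mathfrak h}(X)\le\rho_{\tilde{\mathfrak h}}(X')=\Psi_H(X')$ and $\rho_{\mathfrak g}(X)=\rho_{\mathfrak g}(X')$. So $\beta\le\tilde\beta$.

Suppose $\theta>1/2$, and take $\alpha$ as in Corollary 4. That corollary and (3) give the formula involving $\psi_H$. Let $X$ attain the last maximum in Theorem B(b) for $Y=Y_\alpha$. By (11) and Lemma 1(i), $X^+=Y_\alpha$. Hence
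$$\Psi_H(X)=(\rho+\lambda_H)(Y_\alpha)=\theta\,\rho_{\mathfrak g}(X),$$
and $\theta=\tilde\beta$.

Finally, suppose $V=\{1\}$. Lemma 6 gives $2\rho\kappa(h)\ge\rho_{\mathfrak g}(\kappa_S(\operatorname{pr}h))$. For $t>\tilde\beta$ we get
$$\int_{\tilde H}e^{-2t\rho\kappa}d\nu_{\tilde H}\le\int e^{-t\rho_{\mathfrak g}}d\mu_\Lambda<\infty .$$
So $\theta\le\tilde\beta$. ∎

## 6. Quasi-split groups

### 6.1 Lie subalgebras

For $X\in\mathfrak g$, let $X^+\in\mathfrak a^+$ be the element conjugate to the hyperbolic part of $X$. It depends continuously on $X$.

Let $\mathfrak h$ be any real subalgebra and $\mathfrak j=\mathfrak s\oplus\mathfrak u$ its algebraic hull, with connected group $J$ placed as in §1.3. Chevalley's theorem gives $[\mathfrak j,\mathfrak j]\subset\mathfrak h$. Put
$$\lambda_{\mathfrak h}=\lambda_J,\qquad D_{\mathfrak h}(X)=\rho_{\mathfrak h}(X)-\rho(X^+).$$

**Lemma 10.** *For $\lambda\in\mathfrak a_\iota^+$, the following are equivalent:*

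1. *$\lambda_{\mathfrak h}\le\lambda$;*
2. *$D_{\mathfrak h}(X)\le\lambda(X^+)$ for all $X\in\mathfrak h$;*
3. *the same inequality holds on a maximal semisimple subalgebra of $\mathfrak h$.*

*There is a hyperbolic $X\in\mathfrak h$ with $X^+=\lambda_{\mathfrak h}$ and $D_{\mathfrak h}(X)=|\lambda_{\mathfrak h}|^2$. If $\mathfrak h$ is the Lie algebra of a closed subgroup $H$ with finitely many components, then $\lambda_H=\lambda_{\mathfrak h}$.*

*Proof.* The group $J$ is its own hull, with $\Psi_J=\rho_{\mathfrak j}$. Also $\rho_{\mathfrak j}=\rho_{\mathfrak h}$ on $\mathfrak j$, because $\mathfrak j$ acts trivially on $\mathfrak j/\mathfrak h$. Passing to hyperbolic parts as in the proof of Theorem A, we see that (11) gives $1\Rightarrow2$. The implication $2\Rightarrow3$ is trivial.

Let $Y\in\mathfrak a_\iota^+$. By Theorem B(b), $\lambda_{\mathfrak h}(Y)$ is the maximum of $D_{\mathfrak h}$ on $\mathfrak a_S^+\cap\mathcal P_Y$. On this convex set, $D_{\mathfrak h}=\rho_{\mathfrak s}-\rho_{\mathfrak n/\mathfrak u}$ is concave. Both the set and the function are invariant under $-w_S$, where $w_S$ is the longest element of the Weyl group of $S$.

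So the maximum is attained at a point $X=-w_SX$. Such a point lies in $[\mathfrak s,\mathfrak s]$, which is a maximal semisimple subalgebra of $\mathfrak h$. All such subalgebras are conjugate. Thus condition 3 gives $\lambda_{\mathfrak h}(Y)\le\lambda(X^+)\le\lambda(Y)$. Since both forms are $\iota$-invariant, condition 1 follows.

For $Y=\lambda_{\mathfrak h}$, (11) and Lemma 1(i) give $X^+=Y$. This proves the second assertion.

For the last assertion, $\Gamma$ is finite by (H1), and $\mathfrak h\subset\tilde{\mathfrak h}\subset\mathfrak j$. So $\Psi_H\le\Psi_J$, with equality on $\mathfrak a_S^+\cap[\mathfrak s,\mathfrak s]$. The maxima in Theorem B(b) for $H$ and $J$ therefore agree. ∎

We record two consequences.

- Condition 2 passes to limits. So $\lambda_{\mathfrak h'}\le\lambda_{\mathfrak h}$ whenever $\mathfrak h'$ is a limit of conjugates of $\mathfrak h$.
- By condition 3, $\lambda_{\mathfrak q}=\lambda_{\mathfrak h'}$ whenever $\mathfrak h'$ is an ideal of $\mathfrak q$ with solvable quotient. Indeed, a maximal semisimple subalgebra of $\mathfrak q$ lies in $\mathfrak h'$ and acts trivially on $\mathfrak q/\mathfrak h'$.

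We also need the classical stability of semisimple subalgebras [PR], in the following form.

**Lemma 11.** *Let $\mathfrak s_0\subset\mathfrak h'$ be subalgebras, with $\mathfrak s_0$ semisimple. Every subalgebra sufficiently close to $\mathfrak h'$ contains $\mathfrak s_0$ after conjugation by an element close to $1$.*

*Proof.* Let $E$ be an $\mathfrak s_0$-stable complement to $\mathfrak h'$. A nearby subalgebra is the graph of a small map $\mathfrak h'\to E$. Let $a$ be the restriction of this map to $\mathfrak s_0$. Closure under brackets gives $|da|\ll|a|^2$, where $d$ is the Lie algebra differential.

Conjugation by $\exp\xi$, with $\xi\in E$, changes $a$ to first order by the coboundary $x\mapsto[\xi,x]$. By the implicit function theorem, a small conjugation puts $a$ in a fixed complement to the coboundaries. Since $H^1(\mathfrak s_0,E)=0$, we then have $|a|\ll|da|\ll|a|^2$. So $a=0$. ∎

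### 6.2 Complex pairs

In this subsection $G$ is complex, regarded as a real group. Its root system is reduced and all multiplicities are two.

For $I\subset\Pi$, let $\mathfrak l_I\oplus\mathfrak n_I$ be the standard parabolic subalgebra whose Levi factor has simple roots $I$. Put $\mathfrak s_I=[\mathfrak l_I,\mathfrak l_I]$, and let $\rho_I$ be the sum of the positive roots of $\mathfrak l_I$.

**Proposition 12.** *Let $\mathfrak h$ be a complex subalgebra. There is $I\subset\Pi$ such that $\lambda_{\mathfrak h}=\rho_I^+$ and, for Zariski-generic $g$, the algebras $\mathfrak e=\operatorname{Ad}(g)\mathfrak h$ and $\mathfrak e_0=\mathfrak e\cap(\mathfrak s_I+\mathfrak n_I)$ satisfy*
$$\mathfrak e_0\oplus\mathfrak n_I=\mathfrak s_I\oplus\mathfrak n_I,\qquad[\mathfrak e_0,\mathfrak g]\subset\mathfrak e+\mathfrak n_I.\tag{12}$$

*Proof.* We use limit algebras, as in [BK4], but choose the limit so that it retains a point of equality in Lemma 10.

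*Step 1: degeneration.* Put $\lambda=\lambda_{\mathfrak h}$, and write $Y$ for $\lambda$ viewed as a vector. By Lemma 10, after conjugation $Y\in\mathfrak h$ and $D_{\mathfrak h}(Y)=\lambda(Y)$.

Let $B$ be a Borel subgroup of the centralizer of $Y$, with $\mathfrak b\supset\mathfrak a+i\mathfrak a$. By Borel's fixed point theorem, the closure of $\operatorname{Ad}(B)\mathfrak h$ in the Grassmannian contains a subalgebra $\mathfrak h'$ normalized by $B$. Put $\mathfrak q=\mathfrak h'+\mathfrak b$.

By the two consequences of Lemma 10, $\lambda_{\mathfrak q}\le\lambda$. The nonzero eigenvalues of $Y$ on $\mathfrak h$, $\mathfrak h'$ and $\mathfrak q$ agree, with multiplicities. So $D_{\mathfrak q}(Y)=\lambda(Y)$.

The algebra $\mathfrak q$ is the sum of $\mathfrak a+i\mathfrak a$ and of root spaces. Set $\epsilon_\alpha=1,0,-1$ according as $\mathfrak q$ contains both, one, or neither of $\mathfrak g_{\pm\alpha}$. Then
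$$D_{\mathfrak q}(X)=\sum_{\alpha>0}\epsilon_\alpha|\alpha(X)|\le\lambda(X^+)\quad(X\in\mathfrak a),\qquad\text{with equality at }Y.\tag{13}$$

*Step 2: first variation.* For small $Z$, the vector $Y+Z$ is made dominant by an element of $W$ fixing $Y$. So $\lambda((Y+Z)^+)=\lambda(Y+Z)$, and (13) gives
$$\sum_{\alpha(Y)>0}\epsilon_\alpha\alpha(Z)+\sum_{\alpha>0,\ \alpha(Y)=0}\epsilon_\alpha|\alpha(Z)|\le\lambda(Z).$$
In the second sum $\epsilon_\alpha\ge0$, because $\mathfrak b\subset\mathfrak q$. Adding the inequalities for $Z$ and $-Z$ shows that these $\epsilon_\alpha$ vanish. The remaining inequality is linear in $Z$, so it is an equality.

Put $\Phi_1=\{\alpha:\epsilon_\alpha=1\}$ and $\Phi_{-1}=\{\alpha:\epsilon_\alpha=-1\}$. We have shown that no root in these sets vanishes on $Y$, and that
$$\lambda=\sum_{\beta\in\Phi_1^+}\beta-\sum_{\gamma\in\Phi_{-1}^+}\gamma.\tag{14}$$

*Step 3: integrality.* The set $\Phi_1$ is a root subsystem. For $\beta\in\Phi_1$, the algebra $\mathfrak q$ contains the corresponding $\mathfrak{sl}_2$. So the Weyl group $W_1$ of $\Phi_1$ preserves the roots of $\mathfrak q$, and hence preserves $\Phi_{-1}$.

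Let $\beta$ be a simple root of $\Phi_1^+$. By Step 2,
$$0<\langle\lambda,\beta^\vee\rangle=2-\sum_{\gamma\in\Phi_{-1}^+}\langle\gamma,\beta^\vee\rangle.$$
The terms with $s_\beta\gamma>0$ have sum zero, since these $\gamma$ form an $s_\beta$-stable set. Each term with $s_\beta\gamma<0$ is at least $1$. The latter terms occur in pairs $\gamma,-s_\beta\gamma$, and the two members of a pair are distinct because $\gamma\ne\beta$.

A single pair would make the right side nonpositive, so there is none. Therefore $W_1$ preserves $\Phi_{-1}^+$.

*Step 4: $\mathfrak q$ is parabolic.* Let $w$ be the longest element of $W_1$, and put $X=(Y-wY)/2$. Since $\iota Y=Y$, we have $X\in\mathcal P_Y$, so $\lambda(X^+)\le\lambda(Y)$. Also
$$\sum_{\beta\in\Phi_1^+}|\beta(X)|=\sum_{\beta\in\Phi_1^+}\beta(Y).$$
For $\gamma\in\Phi_{-1}^+$, both $\gamma(Y)$ and $(w\gamma)(Y)$ are positive, by Steps 2 and 3. Hence
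$$|\gamma(X)|<\tfrac12\big(\gamma(Y)+(w\gamma)(Y)\big).$$
If $\Phi_{-1}$ were nonempty, summing would give $D_{\mathfrak q}(X)>D_{\mathfrak q}(Y)=\lambda(Y)$, contradicting (13).

Thus the roots of $\mathfrak q$ form a closed set containing at least one root of each opposite pair. So $\mathfrak q$ is parabolic, with Levi root system $\Phi_1$. Conjugate $\mathfrak q$ and $\mathfrak h'$ so that $\mathfrak q$ contains $\mathfrak l_I$ and is opposite to $\mathfrak l_I\oplus\mathfrak n_I$, for some $I$. By (14), $\lambda=\rho_I^+$.

*Step 5: return to $\mathfrak h$.* Since $\mathfrak q/\mathfrak h'$ is solvable, $\mathfrak s_I$ lies in $\mathfrak h'$ and acts trivially on $\mathfrak q/\mathfrak h'$. Let $Z_I$ be the centralizer of $\mathfrak s_I$ in $G$, with Lie algebra $\mathfrak z_I$. By complete reducibility, $\mathfrak e=\mathfrak h'$ satisfies
$$\mathfrak s_I\subset\mathfrak e,\qquad\mathfrak e\cap\mathfrak n_I=0,\qquad\mathfrak g=\mathfrak n_I+\mathfrak z_I+\mathfrak e.\tag{15}$$
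The last two conditions are Zariski open. By Lemma 11, some conjugate $\mathfrak h_1$ of $\mathfrak h$ satisfies (15). So does $\operatorname{Ad}(z)\mathfrak h_1$, for $z$ in a Zariski neighbourhood $Z'$ of $1$ in $Z_I$.

Condition (15) implies (12), and (12) is invariant under $\exp\mathfrak n_I$. The product map
$$\exp(\mathfrak n_I)\times Z'\times N_G(\mathfrak h_1)\to G$$
is a submersion at the identity, by (15). Its image is constructible with nonempty interior, so it contains a nonempty Zariski-open set. This proves (12) for generic $g$. ∎

By Malcev's conjugacy theorem, (12) implies that $\mathfrak e_0$ is conjugate to $\mathfrak s_I$ under $\exp\mathfrak n_I$. Since $\mathfrak n\subset\mathfrak s_I+\mathfrak n_I$, the same element conjugates $\mathfrak e\cap\mathfrak n$ to $\mathfrak l_I\cap\mathfrak n$. In particular,
$$\text{the image of }\mathfrak e\cap\mathfrak n\text{ in }\mathfrak n/[\mathfrak n,\mathfrak n]\text{ is }\textstyle\bigoplus_{\alpha\in I}\mathfrak g_\alpha.\tag{16}$$

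### 6.3 Proof of Theorem C

Let $G$ be quasi-split, and let $\mathfrak m$ be the centralizer of $\mathfrak a$ in $\mathfrak k$. Then $(\mathfrak m+\mathfrak a+\mathfrak n)_{\mathbb C}$ is a Borel subalgebra of $\mathfrak g_{\mathbb C}$, and $\mathfrak a+i\mathfrak m$ is a Cartan subspace. Apply Proposition 12 to $\mathfrak h_{\mathbb C}$.

Since $G$ is Zariski dense in $G_{\mathbb C}$, condition (12) holds for generic real $g$. By (16), the set $I$ is stable under complex conjugation. It therefore comes from a standard real parabolic subgroup $Q=LN_Q$, and (12) descends to $\mathbb R$.

Malcev's theorem over $\mathbb R$ shows that $\mathfrak n\cap\operatorname{Ad}(g)\mathfrak h$ is $N_Q$-conjugate to $\mathfrak n\cap\mathfrak l$. Its image in $\mathfrak n/[\mathfrak n,\mathfrak n]$ determines $Q$, which proves uniqueness.

*Lower bound for $\lambda_H$.* By (12), after conjugation $\mathfrak h$ contains $[\mathfrak l,\mathfrak l]$, and the $[\mathfrak l,\mathfrak l]$-module $\mathfrak g/\mathfrak h$ is the sum of $\mathfrak n_Q$ and a trivial module. Take $X=\rho_L\in\mathfrak a\cap[\mathfrak l,\mathfrak l]$. Since $\rho_{\mathfrak g}=\rho_{\mathfrak l}+2\rho_{\mathfrak n_Q}$, Lemma 10 gives
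$$\langle\lambda_H,\rho_L^+\rangle\ge D_{\mathfrak h}(X)=\tfrac12\rho_{\mathfrak g}(X)-\rho_{\mathfrak n_Q}(X)=\tfrac12\rho_{\mathfrak l}(X)=|\rho_L|^2.$$

*Upper bound for $\lambda_H$.* The form $\rho_I$ is invariant under complex conjugation. So it vanishes on $i\mathfrak m$, and it restricts to $2\rho_L$ on $\mathfrak a$. For the norm on $\mathfrak a+i\mathfrak m$ given by the complex Killing form, $|\rho_I|=2|\rho_L|$.

By Lemma 10, choose a hyperbolic $X\in\mathfrak h$ with $X^+=\lambda_H$ and $D_{\mathfrak h}(X)=|\lambda_H|^2$. Apply condition 2 of that lemma to $\mathfrak h_{\mathbb C}$, and then Cauchy–Schwarz:
$$2|\lambda_H|^2=D_{\mathfrak h_{\mathbb C}}(X)\le|\rho_I|\,|\lambda_H|=2|\rho_L|\,|\lambda_H|.$$
So $|\lambda_H|\le|\rho_L|$.

The two bounds give $|\lambda_H-\rho_L^+|^2\le0$. Hence $\lambda_H=\rho_L^+$.

The $K$-invariant vectors of $L^2(G/Q)$ form a line, with spherical coefficient $\varphi_{\rho_L}$. So $\lambda_Q=\rho_L^+$ by Theorem B(a). Since $\theta_{G/Q}\ge\beta_{G/Q}\ge1/2$, Theorem B(c) and (1) give $\max(p_{G/H},2)=p_{G/Q}$.

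Finally, $L^2(G/H)$ is tempered exactly when $\rho_L=0$, that is, when $\mathfrak n\cap\operatorname{Ad}(g)\mathfrak h=0$ for generic $g$. This condition on $g$ is Zariski open, so it holds generically as soon as it holds once. ∎
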